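\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bM}{\mathbb M}
\newcommand{\U}{\mathbf U}
\newcommand{\bn}{\mathbf n}
\newcommand{\m}{\mathfrak m}
\newcommand{\M}{\mathfrak M}
\newcommand{\bo}{\boldsymbol\omega}
\newcommand{\OB}{\mathcal O\mathrm B_{\mathrm{dR}}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Cor}{Cor}
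\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\GL}{GL}

\title{A big explicit reciprocity law and Coleman theory\\ for towers of Drinfeld level structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L/\Q_p$ be a finite extension and let $G$ be a versal family of $\pi$-divisible $\OO_L$-modules of dimension one and height $h$. To each degree $h$ Iwasawa cohomology class of the tower of Drinfeld level structures which is unramified along the special fiber, we attach integral top-degree forms on neighborhoods of the level structures in $G^h$. Their Taylor coefficients are Kato's generalized dual exponentials of the class, in all weights and at all levels. This gives the big explicit reciprocity law asked for by Marks, in every height and without restricting to the ordinary locus. Over Lubin-Tate space we prove that the resulting map identifies norm-compatible systems of symbols of units, after extension of scalars, with the $\psi$-invariant top forms on $G^h$. This extends Coleman's theory from Lubin-Tate extensions to the Lubin-Tate tower of any height.
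\end{abstract}

\section{Introduction}

Let $L/\Q_p$ be a finite extension with ring of integers $\OO$, uniformizer $\pi$ and residue field $\F_q$. Let $\G$ be a Lubin-Tate formal $\OO$-module for $\pi$, and let $(x_n)$ generate its Tate module. Coleman \cite{Col} showed that a norm-compatible system $u$ of units in the fields $L_n=L(x_n)$ consists of the values $\theta_u(x_n)$ of one function $\theta_u$ on $\G$. The form $\dlog\theta_u$ is fixed by the trace $\psi$ along $[\pi]$, and it encodes the dual exponentials of $u$. To be precise, twist the Kummer class of $u$ by $(T\G)^{\otimes-(s+1)}$, corestrict to $L_m$, and apply $\exp^*$. Call the result $\lambda_{s,m}(u)$.

\begin{thm}[{\cite[II, \S2]{K93}}]\label{thm:height-one}
Let $\omega$ be a basis of the invariant differentials of $\G$, with dual derivation $\partial$. For $s\ge0$ and $m\ge1$,
\[\lambda_{s,m}(u)=\frac{\pi^{-m(s+1)}}{s!}\,(\partial^{s+1}\log\theta_u)(x_m)\,\omega^{\otimes(s+1)}.\]
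\end{thm}

Schneider and Venjakob \cite{SV} realize $u\mapsto\dlog\theta_u$ as a big dual exponential map on Iwasawa cohomology. In the language of Marks \cite[\S1.1]{Ma}, the formulas of theorem~\ref{thm:height-one} are \emph{little} explicit reciprocity laws, and their packaging into one form on $\G$ is a \emph{big} one.

Kato \cite{K99} also proved little laws for one-dimensional groups of any height $h$ over a base of relative dimension $h-1$. For $h=2$ they connect the Beilinson-Kato Euler system with Eisenstein series \cite{K04}. Marks posed the problem of finding a big law in this setting, and named it as a main motivation for $L$-typical prisms. He proposed to seek it over the ordinary locus of a modular curve, using imperfect prisms which receive the functions on the universal $p$-divisible group. We prove such a law for all $L$ and $h$, over the whole base.

Let $G$ be a $\pi$-divisible $\OO$-module of dimension one and height $h=d+1$ over a ring $R$, and assume that $G$ is versal (definition~\ref{defn:versal}). The main examples are the universal elliptic curve over a small affine open of a $p$-adically completed modular curve, and the universal deformation of a formal $\OO$-module. Let $R_n$ classify Drinfeld bases $x_n=(x_{0,n},\dots,x_{d,n})$ of $G[\pi^n]$, and put
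\[H^h_{\mathrm{Iw}}=\varprojlim_n H^h(R_n[1/p],\Z/p^n(h)).\]
Call a class \emph{unramified} if its residues vanish along the special fibers of all the $R_n$. For $h=1$ these are the classes of units. For $a\in\Z_{\ge0}^h$ with $|a|=s$, Kato's construction gives maps
\[\lambda_{a,m}:H^h_{\mathrm{Iw}}\longrightarrow\omega_G^{\otimes(h+s)}\otimes_RR_m[1/p],\]
which we recall in \S\ref{sec:exp}. Let $U_m$ be the formal completion of $G^h$ along $x_m$, and let $\Omega_m$ be its module of relative $h$-forms. Write $\bo=\omega_0\wedge\dots\wedge\omega_d$, where $\omega_i$ is the pullback of a basis $\omega$ of $\omega_G$ from the $i$th factor. Let $\partial_i$ be the dual derivations, and let $\psi:\Omega_{m+1}\to\Omega_m$ be the trace along $[\pi]$.

\begin{thm}\label{thm:intro-big}
Let $z=(z_n)\in H^h_{\mathrm{Iw}}$ be unramified.
\begin{enumerate}
\item[(1)] There is a unique element $\Exp^*(z)=(F_m\bo)_m$ of $\varprojlim_\psi\Omega_m$ such that, for all $m\ge1$ and all $a$, with $s=|a|$,
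\[\lambda_{a,m}(z)=\frac{\pi^{-m(h+s)}}{s!}\,(\partial_0^{a_0}\cdots\partial_d^{a_d}F_m)(x_m)\,\omega^{\otimes(h+s)}.\]
\item[(2)] Suppose that each $z_n$ is the value at $x_n$ of a sum $\theta_n$ of symbols of units on $U_n$. Then
\[F_m\bo=\lim_{n\to\infty}\psi^{n-m}(\dlog\theta_n).\]
\end{enumerate}
\end{thm}

Part (1) is an integrality statement: the generating series of the dual exponentials is a form on $U_m$, with no denominators. In part (2) the lifts $\theta_n$ need not be compatible with each other. For the Beilinson-Kato class, $\Exp^*$ is the wedge of the logarithmic differentials of two theta functions (example~\ref{ex:siegel}).

More is true at supersingular points. Let $Q=q^h$, let $G_0$ be a formal $\OO$-module over $\F_Q$ with $[\pi](X)=X^Q$, and let $G/R$ be its universal deformation. Then every $\Omega_m$ equals $\Omega=R[[X_0,\dots,X_d]]\,\bo$. Let $\U$ be the module of norm-compatible systems of symbols of units of the $R_n$, formed in the cohomology of the rigid analytic Lubin-Tate tower (definition~\ref{defn:U}). For $h=1$ it is the module of norm-compatible principal units.

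\begin{thm}\label{thm:intro-coleman}
Let $G/R$ be the universal deformation of $G_0$.
\begin{enumerate}
\item[(1)] For each $z\in\U$ there is a single form $\Exp^*(z)\in\Omega^{\psi=1}$ which satisfies the formula of theorem~\ref{thm:intro-big}(1) for all $a$ and $m$.
\item[(2)] The map $\Exp^*$ induces an isomorphism
\[R\mathbin{\widehat\otimes}_{\Z_p}\U\xrightarrow{\ \sim\ }\Omega^{\psi=1}.\]
\item[(3)] Reduction to $G_0^h$ identifies $\U/p$ with the $h$-forms on $\F_Q[[X_0,\dots,X_d]]$ fixed by the Cartier operator.
\end{enumerate}
\end{thm}

In particular, one point of Lubin-Tate space already sees all of $\U$.

\begin{cor}\label{cor:point}
Let $H$ be a deformation of $G_0$ over the integers $\OO_K$ of a finite extension of $L$. Then $\OO_K\otimes_{\Z_p}\U\cong(\Omega^h_{H^h/\OO_K})^{\psi=1}$. A class $z\in\U$ is zero as soon as all the $\lambda_{a,1}(z)$ vanish at one classical point of the space of level one.
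\end{cor}

\begin{rmk}
We treat Iwasawa cohomology with coefficients in $\Z_p(h)$, which is the setting of Kato's laws, and not with coefficients in a general local system. Classes with nonzero residues would require forms with poles and are not considered. We prove that $\Exp^*$ is an isomorphism only in the situation of theorem~\ref{thm:intro-coleman}.
\end{rmk}

\subsection{Earlier reciprocity laws and Coleman theories}

Suppose that $z_n=\{\theta_{0,n}(x_{0,n}),\dots,\theta_{d,n}(x_{d,n})\}$ for norm-compatible functions $\theta_{i,n}$ on $G$. Then our formula for $\lambda_{a,m}(z)$ is Kato's \cite{K99}, up to normalization, and we claim nothing new about it. Kato works at the generic point of the special fiber, where $G$ is ordinary. The point of theorems~\ref{thm:intro-big} and \ref{thm:intro-coleman} is to start from a cohomology class and to produce the function on the group, as Coleman did.

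The closest earlier work is Fukaya's. She constructed Coleman power series for $K_2$ \cite{Fu1}, applied them to Beilinson elements \cite{Fu2}, and used Coleman power series for $K$-groups to give formulas for dual exponential maps \cite{Fu3}. Her towers are Kummer towers of the multiplicative group, which model the ordinary locus when $L=\Q_p$. Their transition maps are congruent to Frobenius, as in Scholl's theory of higher fields of norms \cite{Sl}. At a supersingular point such a congruence holds only modulo the maximal ideal of $R$. To our knowledge, no Coleman theory was known there for any $h\ge2$. The appearance of $G_0^h$ in theorem~\ref{thm:intro-coleman} parallels Weinstein's description of the tower at infinite level \cite{We}. In other directions, Sano and Venjakob \cite{SaV} give a new proof of theorem~\ref{thm:height-one}, and Kiyohara \cite{Ki} constructs $(\varphi,\Gamma)$-modules for the torsion tower of a single formal group of any height.

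\subsection{Overview of the proofs}

Everything rests on a congruence at finite level, theorem~\ref{thm:finite}, which holds for arbitrary symbols of units. The idea of working modulo $\pi^n$ with bounded error is Kato's. We check the congruence on a generic residue disc. There each component of $R_n$ is the quotient $A/I$ of an imperfect $L$-typical prism of the kind Marks proposed. We represent a symbol by integrating its $\dlog$ form over simplices whose vertices are Galois conjugates of an $\mathrm A_{\inf}$-point of $A$. This is the van Est map in the form given by Dupont \cite{Du}; Lie algebra methods were used for the Beilinson-Kato class by Colmez and Wang \cite{Cz,Wa}. Our form has top degree, so it stays closed when multiplied by any function. Kato's twist modulo $\pi^n$ therefore lifts to an actual cocycle, whose dual exponential is a residue.

For theorem~\ref{thm:intro-coleman} we show that symbols on the Lubin-Tate tower are generated by those whose last $h-1$ entries each depend on one coordinate. These entries miss one of the $h$ coordinates. Corestriction in the missing direction is then a norm of functions, and Coleman's contraction argument applies to it.

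\subsection{Structure of the paper}

In \S\ref{sec:level} we describe the towers and the forms on them, and in \S\ref{sec:exp} the dual exponential maps. The congruence at finite level is proved in \S\ref{sec:finite}. Theorem~\ref{thm:intro-big} is deduced in \S\ref{sec:big}. Theorem~\ref{thm:intro-coleman} and corollary~\ref{cor:point} are proved in \S\ref{sec:coleman}.

\section{Level structures and top-degree forms}\label{sec:level}

This section sets up the target of the big dual exponential map and describes it on a generic residue disc. Let $k$ be a perfect field containing $\F_q$, and let $W=W_L(k)$ be its ring of ramified Witt vectors. Fix $h\ge1$ and put $d=h-1$.

\subsection{Basic theory}

\begin{defn}\label{defn:versal}
A \emph{versal pair} $(R,G)$ consists of a ring $R$ which is either
\begin{enumerate}
\item[(a)] the $\pi$-adic completion of an \'etale $W[u_1^{\pm1},\dots,u_d^{\pm1}]$-algebra, with $R/\pi$ a domain, or
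\item[(b)] the power series ring $W[[u_1,\dots,u_d]]$,
\end{enumerate}
and a $\pi$-divisible $\OO$-module $G$ over $R$ of dimension one and height $h$. We require that $\omega_G$ is free and that the Kodaira-Spencer map is an isomorphism.
\end{defn}

Here $\OO$ acts on $\operatorname{Lie}G$ through $\OO\to R$. The coordinates and the freeness of $\omega_G$ are only local conveniences.

Let $R_n$ represent Drinfeld bases of $G[\pi^n]$, for $n\ge1$. We use the following facts from \cite[\S4]{Dr} and \cite[II.2]{HT}. The ring $R_n$ is regular and finite projective over $R$, and $R_n[1/p]$ is the $\GL_h(\OO/\pi^n)$-torsor of bases. The universal basis $x_n$ embeds $S_n=\Spf R_n$ in $G^h$, and $S_{n+1}=[\pi]^{-1}(S_n)$.

Let $\cA_n$ be the ring of functions on the formal completion $U_n$ of $G^h$ along $S_n$. Let $\cI_n$ be the ideal of $S_n$, and put $\Omega_n=\cA_n\bo$. Since $\cA_n$ is $\cI_n$-adically complete, units of $R_n$ lift to units of $\cA_n$. The map $[\pi]:U_{n+1}\to U_n$ is finite flat, and $[\pi]^*\bo=\pi^h\bo$. So its trace on top forms is
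\[\psi:\Omega_{n+1}\to\Omega_n,\qquad \psi(F\bo)=\pi^{-h}\Tr_{[\pi]}(F)\,\bo.\]
We also write $\psi(F)$ for the coefficient of $\bo$ here. The chain rule gives
\begin{equation}\label{eq:psi-partial}
\psi\circ\partial_i=\pi\,\partial_i\circ\psi.
\end{equation}
For $a\in\Z_{\ge0}^h$ with $|a|=s$, define
\[\ev_{a,m}(F\bo)=\frac{\pi^{-m(h+s)}}{s!}(\partial^aF)(x_m)\,\omega^{\otimes(h+s)}.\]
This does not depend on $\omega$. By (\ref{eq:psi-partial}),
\begin{equation}\label{eq:trace-ev}
\Tr_{R_n/R_m}\circ\ev_{a,n}=\ev_{a,m}\circ\,\psi^{n-m}.
\end{equation}

\begin{lem}\label{lem:taylor}
For $l\ge1$, the $R$-module $\Omega_m/\cI_m^l$ is finite projective and commutes with base change. The maps $\ev_{a,m}$ with $|a|<l$ give an isomorphism
\[(\Omega_m/\cI_m^l)[1/p]\cong\bigoplus_{|a|<l}\omega_G^{\otimes(h+|a|)}\otimes R_m[1/p].\]
\end{lem}
\begin{proof}
The flat map $R\to R_m$ of regular rings is a local complete intersection, and $G^h$ is formally smooth. Hence each $\cI_m^i/\cI_m^{i+1}$ is finite projective over $R_m$, which gives the first claim. After inverting $p$, the ring $R_m$ becomes \'etale over $R$, and the second claim is Taylor's formula.
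\end{proof}

\subsection{The generic disc}\label{ssec:disc}

Let $\kappa$ be an algebraic closure of the fraction field of $R/\pi$, and put $W'=W_L(\kappa)$. The $u_i$ form a $p$-basis of $R/\pi$. So $R\to\kappa$ lifts to $W'$, and Taylor expansion in the $u_i$ extends this lift to a map $R\to R'$, where $R'$ is a power series ring in $d$ variables over $W'$. This map factors through the completion of $R_{(\pi)}$. It is injective modulo $\pi$, so
\begin{equation}\label{eq:intersect}
R[1/p]\cap R'=R.
\end{equation}

By versality, the connected part of $G_\kappa$ has height one, and $G_{R'}$ is the universal deformation of $G_\kappa$. Serre-Tate theory for $\OO$-modules \cite[\S4]{Dr} gives coordinates $R'=W'[[y_1,\dots,y_d]]$ in which
\[G_{R'}=(\G\times L^d)/\OO^d.\]
Here the $j$th basis vector $b_j$ of $\OO^d$ maps to $(y_j,b_j)$. On this disc we take $\omega=d\log_\G$, and we put $\ell_j=\log_\G(y_j)$.

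Over $R'$, the connected components of $S_n$ correspond to the surjections $\OO^h\to(\OO/\pi^n)^d$. The group $\GL_h(\OO)$ permutes them transitively. The \emph{standard} component of $U_n$ consists of the tuples
\[\bigl((X_0,0),\ (X_1,\pi^{-n}b_1),\ \dots,\ (X_d,\pi^{-n}b_d)\bigr),\]
and its ring of functions is $W'[[X_0,\dots,X_d,y_1,\dots,y_d]]$. In it, $S_n$ is cut out by the equations
\[q_n(X_0)=0,\qquad y_j=[\pi^n](X_j)\quad(1\le j\le d),\]
where $q_n=[\pi^n]/[\pi^{n-1}]$. So the standard component of $S_n$ has ring of functions
\[A/q_n(X_0),\qquad A=W'[[X_0,\dots,X_d]].\]
With the Frobenius lift $X_i\mapsto[\pi](X_i)$, the pair $(A,(q_n(X_0)))$ is an $L$-typical prism in the sense of \cite{Ma}. We view $A$ as the ring of functions on $\G^h$, and define $\psi$ and $\ev_{a,n}$ on its top forms by the same formulas as above. Formula (\ref{eq:trace-ev}) holds for them as well.

\section{Dual exponential maps}\label{sec:exp}

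We now recall Kato's dual exponential map and extend it, up to a controlled error, to torsion classes. Fix a versal pair. In case (b), let $B^{(j)}$ be the affinoid algebra of the polydisc $|u_i|\le|\pi|^{1/j}$, for $j\ge1$. Let $B$ be either $R[1/p]$ with its $\pi$-adic norm or one of the $B^{(j)}$, and put $B_n=B\otimes_RR_n$. By $H^i(B_n,-)$ we mean continuous cohomology of the fundamental group, taken on each connected component.

\subsection{Construction}

Let $T$ be the Tate module of $G$ over $B$. Its $\OO$-dual $T^*$ is de Rham. The Galois invariants $D$ of $T^*\otimes_\OO\OB$ form a filtered connection of rank $h$ over $B$, with $\Fil^0=D$, $\Fil^1=\omega_G\otimes B$ and $\Fil^2=0$. The Kodaira-Spencer isomorphism $\omega_G\otimes(D/\Fil^1)^\vee\cong\Omega^1_B$ gives
\begin{equation}\label{eq:KS}
\det D\otimes\Omega^d_B\cong\omega_G^{\otimes h}\otimes B.
\end{equation}
For $s\ge0$, put
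\[T_s=\Sym^sT^*\otimes\det T^*,\qquad D_s=\Sym^sD\otimes\det D.\]
We filter de Rham complexes by placing $\Omega^i_B$ in degree $i$.

\begin{lem}\label{lem:koszul}
For $r\ge h$, the complex $\gr^r(D_s\otimes\Omega_B^\bullet)$ is acyclic unless $r=h+s$. For $r=h+s$ it is $\omega_G^{\otimes(h+s)}\otimes B$, placed in degree $d$.
\end{lem}
\begin{proof}
The term of degree $i$ is $\omega_G^{\otimes b}\otimes\Sym^{s-b}(D/\Fil^1)\otimes\det D\otimes\Omega_B^i$, where $b=r-1-i$. We have $b\ge0$, and $b\ge1$ if $i<d$. By Kodaira-Spencer, up to a line bundle and the nonzero factors $b$ in the differentials, this is the part of degree $h+s-r$ of the Koszul complex of $D/\Fil^1$. That part is exact unless $h+s-r=0$. The last claim follows from (\ref{eq:KS}).
\end{proof}

We use the following standard theorem. For a de Rham representation $V$ with filtered connection $D_V$, and for each $r$, the map
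\[\gr^r(D_V\otimes\Omega^\bullet_{B_n})\oplus\gr^r(D_V\otimes\Omega^\bullet_{B_n})[-1]\xrightarrow{(1,\ \log\chi_{\mathrm{cyc}})}R\Gamma\bigl(B_n,V\otimes\gr^r(\OB\otimes\Omega^\bullet)\bigr)\]
is a quasi-isomorphism, and the target equals $R\Gamma(B_n,V\otimes\gr^r\mathrm B_{\mathrm{dR}})$ by the Poincar\'e lemma. This goes back to Hyodo \cite{Hy} and Kato \cite{K99}; see \cite[corollary~6.13, proposition~6.16]{Sz}. The proof uses the perfectoid algebra obtained from $p$-power roots of unity and of unit coordinates. It applies equally to $W[[u]][1/p]$, with the coordinates $1+u_i$. The period rings for this base are constructed in \cite{Br}.

Fix $s$ and put $N=h+s+1$. Let $\overline B{}^+$ be the completed integral closure of $B^\circ$ in a universal cover of $B$. Put $\mathrm A_{\inf}=W_L(\overline B{}^{+\flat})$, and let $\xi$ generate the kernel of $\mathrm A_{\inf}\to\overline B{}^+$. Set
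\[\bA=\mathrm A_{\inf}/\xi^N,\qquad\bB=\bA[1/p],\qquad\bM=T_s\otimes_\OO\xi^h\bB.\]
The lattice $T_s\otimes\xi^h\bA$ makes $\bM$ a Banach space with a Galois invariant norm. The theorem just quoted and lemma~\ref{lem:koszul} give
\begin{equation}\label{eq:cohomology}
E:H^h(B_n,\bM)\xrightarrow{\ \sim\ }\omega_G^{\otimes(h+s)}\otimes B_n,\qquad H^{h+1}(B_n,\bM)=0.
\end{equation}
The map $E$ commutes with change of $B$, including the change along $R\to R'$, and it takes corestriction to trace. It depends on sign conventions only through a sign determined by $h$. We fix that sign so that lemma~\ref{lem:residue} holds as written.

The period $t_{\mathrm{cyc}}^h$ maps $T_s(h)$ to $\bM$. Composing with $E$ gives the dual exponential map $\exp^*$ on $H^h(B_n,T_s(h))$.

\subsection{Torsion classes}\label{ssec:torsion}

From now on, $O(\pi^n)$ denotes a quantity of norm at most $C|\pi|^n$, where $C$ depends only on $(R,G)$, $B$, $m$ and $s$. The word \emph{bounded} means $O(1)$.

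\begin{lem}\label{lem:continuity}
The map $E$ is induced by a continuous linear map $\widetilde E$ on the space $C^h(B_m,\bM)$ of continuous cochains. If $\widetilde E'$ is another such map, then $|\widetilde E(c)-\widetilde E'(c)|$ is at most a constant times $|\delta c|$.
\end{lem}
\begin{proof}
Write $Z^i\subset C^i$ for the cocycles. By lemma~\ref{lem:koszul}, $H^h(B_m,\bM)$ equals $H^h(B_m,T_s\otimes\xi^{h+s}\bB)$. The latter coefficients form a $B_m$-module, and $E$ is $B_m$-linear on this group. Choosing a cocycle which represents $\omega^{\otimes(h+s)}$, we obtain a continuous surjection of Banach spaces
\[C^{h-1}\oplus B_m\longrightarrow Z^h.\]
It is open, so $E$ is continuous on $Z^h$. By (\ref{eq:cohomology}), $\delta:C^h\to Z^{h+1}$ is surjective. A surjection of $\Q_p$-Banach spaces has a continuous linear section, so $C^h\cong Z^h\oplus Z^{h+1}$. Both claims follow.
\end{proof}

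Given $c\in H^h(B_m,T_s(h)/\pi^n)$, lift a representing cocycle to a cochain with values in $T_s(h)$, and apply $\widetilde E$. We denote the result by $\exp^*(c)$. It is well defined up to $O(\pi^n)$. By lemma~\ref{lem:continuity}, it commutes with change of $B$ up to $O(\pi^n)$.

Over $B_n$, the level structure gives a basis $e_0,\dots,e_d$ of $T/\pi^n$. For $|a|=s$ we get an invariant vector
\[v_a=(e_0^*)^{a_0}\cdots(e_d^*)^{a_d}\otimes(e_0^*\wedge\dots\wedge e_d^*)\in T_s/\pi^n.\]
Write $\Cor_{n,m}$ for corestriction from $B_n$ to $B_m$.

\begin{defn}
For $z=(z_n)\in\varprojlim_nH^h(B_n,\Z/p^n(h))$, put
\[\lambda_{a,m}(z)=\lim_{n\to\infty}\exp^*\bigl(\Cor_{n,m}(z_n\cup v_a)\bigr).\]
\end{defn}

The classes $\Cor_{n,m}(z_n\cup v_a)$ are compatible by the projection formula. So the limit exists, and it is $\exp^*$ of any class in $H^h(B_m,T_s(h))$ which lifts them.

\section{The reciprocity law at finite level}\label{sec:finite}

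This section proves the following congruence. It assumes no norm compatibility.

\begin{thm}\label{thm:finite}
Fix a versal pair, $m\ge1$ and $a\in\Z^h_{\ge0}$. Let $n\ge m$, let $\theta_0,\dots,\theta_d\in\cA_n^\times$, and put $\eta=\dlog\theta_0\wedge\dots\wedge\dlog\theta_d\in\Omega_n$. Then
\[\exp^*\Cor_{n,m}\bigl(\{\theta_0(x_n),\dots,\theta_d(x_n)\}\cup v_a\bigr)=\ev_{a,m}(\psi^{n-m}\eta)+O(\pi^n).\]
The implied constant is independent of $n$ and of the $\theta_i$.
\end{thm}

Both sides are bounded, so we may assume that $p^2$ divides $\pi^n$. In \S\ref{ssec:simplices} and \S\ref{ssec:residue} we work over the affinoid $B'=W'\langle y_1/\pi,\dots,y_d/\pi\rangle[1/p]$ inside the generic disc. We fix a connected component of $B'_n$ which lies in the standard component of $S_n$, and we let $\Pi$ be its fundamental group. In these two subsections $B'_n$ denotes that component, and $x_n$ denotes the point $(X_0,\dots,X_d)$ of $\G^h$ over it.

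\subsection{Integration over simplices}\label{ssec:simplices}

Choose points $x_{n'}\in\G^h(\overline B{}^+)$ for $n'\ge n$ with $[\pi]x_{n'+1}=x_{n'}$. They define a basis $e_0,\dots,e_d$ of $T$, and hence a lift of $v_a$ to $T_s$, which we denote by $v$. For a vector $w=(w_0,\dots,w_d)$, let $g(w)$ be the linear map
\[e_i\longmapsto e_i+\pi^nw_ie_0\qquad(0\le i\le d).\]
An element $\gamma\in\Pi$ acts on $T$ as $g(w(\gamma))$ for some $w(\gamma)\in\OO^h$. Here $\chi=1+\pi^nw_0$ is the Lubin-Tate character, and
\begin{equation}\label{eq:cocycle}
w(\gamma\gamma')=w(\gamma)+\chi(\gamma)w(\gamma').
\end{equation}

Let $\tilde x=\lim_{n'}[\pi^{n'-n}](\hat x_{n'})\in\G^h(\mathrm A_{\inf})$, where $\hat x_{n'}$ is any lift of $x_{n'}$. This is Fontaine's canonical lift of $x_n$; compare \cite[\S3.3, \S4.1]{Ma}. Define periods
\[t=\log_\G([\pi^n]\tilde x_0),\qquad\tau_j=\log_\G([\pi^n]\tilde x_j-_\G y_j)\quad(1\le j\le d),\]
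where the subscripts on $\tilde x$ denote coordinates. Then $t$ generates $\Fil^1\mathrm B^+_{\mathrm{dR}}$, and $\tau_j\in\Fil^1\OB^+$ satisfies $\nabla\tau_j=-d\ell_j$. We have
\begin{equation}\label{eq:lift}
\tilde x=x_n+_\G\exp_\G\bigl(\pi^{-n}(t,\tau_1,\dots,\tau_d)\bigr),\qquad\gamma\tilde x=\tilde x+_\G\exp_\G(t\,w(\gamma)).
\end{equation}
The first identity holds because both sides lift $x_n$ and have the same image under $[\pi^n]$. The second follows from the action of $\gamma$ on the $x_{n'}$. In particular $\gamma(t,\tau)=(t,\tau)+\pi^nt\,w(\gamma)$.

We use homogeneous cochains on $\Pi$. Given $(\gamma_0,\dots,\gamma_l)\in\Pi^{l+1}$, let $\sigma_0,\dots,\sigma_l$ be the barycentric coordinates on the simplex $\Delta^l$, and put
\[w(\sigma)=\sum_i\sigma_iw(\gamma_i),\qquad\tilde x(\sigma)=\tilde x+_\G\exp_\G(t\,w(\sigma)).\]
Pullback along $\tilde x(\sigma)$ takes forms on $\Spf A$ to polynomial forms on $\Delta^l$ with coefficients in $\bB$. Explicitly,
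\[F\longmapsto\sum_{|b|<N}\frac{(\partial^bF)(\tilde x)}{b!}(t\,w(\sigma))^b,\qquad\omega_i\longmapsto t\,dw_i(\sigma).\]
These polynomial forms have degree less than $N$ and bounded coefficients. For an $l$-form $\alpha$ on $\Spf A$, define
\[I(\alpha)(\gamma_0,\dots,\gamma_l)=\int_{\Delta^l}\tilde x(\sigma)^*\alpha\ \in\ \xi^l\bB.\]
This is a continuous bounded cochain, and it is equivariant by (\ref{eq:cocycle}) and (\ref{eq:lift}). Stokes' formula gives $\delta I(\alpha)=I(d\alpha)$.

\begin{lem}\label{lem:kummer}
Let $\theta_0,\dots,\theta_d\in A^\times$, and put $\eta=\bigwedge_i\dlog\theta_i$. The symbol $\{\theta_0(x_n),\dots,\theta_d(x_n)\}$ is represented by a $\Z_p(h)$-valued cocycle whose image in $\xi^h\bB$ differs from $I(\eta)$ by the coboundary of a bounded cochain.
\end{lem}
\begin{proof}
Let $\theta\in A^\times$, and choose a compatible system $u^\flat$ of $p$-power roots of $\theta(x_n)$. The image of the Kummer cocycle is $(\gamma_0,\gamma_1)\mapsto\log(\gamma_1[u^\flat]/\gamma_0[u^\flat])$. On the other hand,
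\[I(\dlog\theta)(\gamma_0,\gamma_1)=\log\bigl(\theta(\gamma_1\tilde x)/\theta(\gamma_0\tilde x)\bigr).\]
The difference is the coboundary of $\log(\theta(\tilde x)/[u^\flat])$. This element is bounded, because $\theta(\tilde x)/[u^\flat]\in1+\xi\bA$ and $\xi^N=0$.

It remains to compare cup products with wedge products. Integration of rational polynomial forms on simplicial sets is multiplicative up to a natural chain homotopy \cite[\S3]{BG}. By naturality, the value of the homotopy on a simplex is a universal $\Q$-bilinear functional of the two forms on that simplex. Extend it $\bB$-bilinearly. For closed forms $\alpha$ and $\beta$ on $\Spf A$ we get
\[I(\alpha\wedge\beta)-I(\alpha)\cup I(\beta)=\delta H(\alpha,\beta),\]
where $H(\alpha,\beta)$ is continuous and equivariant, with values in $\xi^{\deg\alpha+\deg\beta}\bB$. Only polynomials of degree less than $N$ occur, so $H(\alpha,\beta)$ is bounded. Apply this $d$ times.
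\end{proof}

The next lemma is where we use that $\eta$ has top degree.

\begin{lem}\label{lem:twist}
For an $h$-form $\eta$ on $\Spf A$, the formula
\[c_\eta(\gamma_0,\dots,\gamma_h)=\int_{\Delta^h}\tilde x(\sigma)^*\eta\cdot g(w(\sigma))v\]
defines a continuous cocycle with values in $\bM$. Moreover $c_\eta=I(\eta)\cup v+O(\pi^n)$.
\end{lem}
\begin{proof}
We have $g(w(\sigma))v=v+\sum_{i\ge1}\pi^{ni}v^{(i)}(\sigma)$, where $v^{(i)}$ is a polynomial of degree $i$ with coefficients in $T_s$. Integrating the $i$th term introduces a denominator dividing $(i+N+h)!$. Since $p^2$ divides $\pi^n$, the series of integrals converges uniformly, and its terms with $i\ge1$ contribute $O(\pi^n)$. Also $\gamma_hv=v+O(\pi^n)$. This proves continuity and the congruence.

Equivariance follows from (\ref{eq:cocycle}). The integrand is the pullback, along $\sigma\mapsto w(\sigma)$, of an $h$-form in the $h$ variables $w_0,\dots,w_d$. It is therefore closed, and Stokes' formula on $\Delta^{h+1}$ shows that $c_\eta$ is a cocycle.
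\end{proof}

\subsection{A residue computation}\label{ssec:residue}

\begin{lem}\label{lem:residue}
For every $h$-form $\eta=F\bo$ on $\Spf A$, we have $E(c_\eta)=\ev_{a,n}(\eta)$.
\end{lem}
\begin{proof}
The module $D$ has the basis
\[\omega=te_0^*+\sum_{j\ge1}\tau_je_j^*,\qquad e_1^*,\ \dots,\ e_d^*.\]
Here $\nabla\omega=-\sum_je_j^*\,d\ell_j$. The vectors $e_1^*,\dots,e_d^*$ are horizontal, and so is $\mu=\omega\wedge e_1^*\wedge\dots\wedge e_d^*$. Write $d\ell=d\ell_1\wedge\dots\wedge d\ell_d$. The isomorphism (\ref{eq:KS}) sends $\mu\otimes d\ell$ to $\pm\omega^{\otimes h}$. All signs suppressed below depend only on $h$.

\emph{Step 1: a larger complex.} Regard $t$ and the $\tau_j$ as formal variables. Let $\mathcal E^\bullet$ be the de Rham complex of $B'_n[[t,\tau_1,\dots,\tau_d]][1/t]$ with coefficients in the pullback of $D_s$. Filter it by giving degree one to each of $t,\tau_j,dt,d\tau_j,d\ell_j$. Given $(\gamma_0,\dots,\gamma_l)$ and a form in $\mathcal E^\bullet$, replace the variables by the periods
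\[(t,\tau)+\pi^nt\,w(\sigma),\]
replace $d$ by $d_\sigma+\nabla$, and integrate over $\Delta^l$. Modulo $\Fil^N$ only finitely many monomials in $t^{\pm1}$ and $\tau$ occur, and the integrals converge as in lemma~\ref{lem:twist}. By Stokes' formula this defines a map of complexes
\[J:\Fil^h\mathcal E^\bullet\longrightarrow\operatorname{Tot}C^\bullet\bigl(\Pi,\ T_s\otimes(\Fil^h/\Fil^N)(\OB\otimes\Omega^\bullet)\bigr).\]
The target computes $H^*(\Pi,\bM)$, by the Poincar\'e lemma.

\emph{Step 2: a preimage of $c_\eta$.} Guided by (\ref{eq:lift}), put
\begin{align*}
\hat\eta&=\pi^{-nh}F\bigl(x_n+_\G\exp_\G(\pi^{-n}(t,\tau))\bigr)\,dt\wedge\bigwedge_{j\ge1}(d\tau_j+d\ell_j),\\
\hat v&=t^{-a_0-1}\Bigl(\omega-\sum_{j\ge1}\tau_je_j^*\Bigr)^{a_0}\prod_{j\ge1}(e_j^*)^{a_j}\otimes\mu.
\end{align*}
The second expression is $v$ written in the basis of $D$. We have $\hat\eta\hat v\in\Fil^h\mathcal E^h$. The form $\hat\eta$ is a pullback of $\eta$, so it is closed. The form $d\hat v$ lies in the ideal generated by $dt$ and the $d\tau_j+d\ell_j$. Hence $\hat\eta\hat v$ is closed. The substitution of step 1 takes $\hat\eta$ to $\tilde x(\sigma)^*\eta$, because $\tilde x(\sigma)$ is horizontal, and it takes $\hat v$ to $g(w(\sigma))v$. Thus $J(\hat\eta\hat v)=c_\eta$.

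\emph{Step 3: taking the residue.} The Euler vector fields $t\partial_t$ and $\sum_j\tau_j\partial_{\tau_j}$ give a bigrading on $\mathcal E^\bullet$. Contraction with either of them preserves the filtration. By Cartan's formula, a closed form in $\Fil^h$ is cohomologous in $\Fil^h$ to its part of bidegree $(0,0)$. For $\hat\eta\hat v$ that part is $\frac{dt}t\wedge\alpha$, where
\[\alpha=\frac{\pi^{-n(h+a_0)}}{a_0!}(\partial_0^{a_0}F)(x_n)\ \omega^{a_0}\prod_{j\ge1}(e_j^*)^{a_j}\otimes\mu\otimes d\ell.\]
Its image under $J$ is $\pm\log\chi\cup\alpha$. The cocycle $\log\chi-\log\chi_{\mathrm{cyc}}$ is the coboundary of a logarithm of the unit $t/t_{\mathrm{cyc}}$ of $\mathrm B^+_{\mathrm{dR}}(\mathbb C_p)$. So, up to sign, $E(c_\eta)$ is the class of $\alpha$ in $H^d(\Fil^h(D_s\otimes\Omega^\bullet))$.

\emph{Step 4: integration by parts.} Let $f\in B'_n$ and $0\le b<s$, and let $P$ be a monomial of degree $s-b-1$ in $e_1^*,\dots,e_d^*$. The form $f\omega^{b+1}P\otimes\mu\otimes\bigwedge_{i\ne j}d\ell_i$ lies in $\Fil^h$. Applying $\nabla$ to it gives the relation
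\[f\,\omega^be_j^*P\otimes\mu\otimes d\ell\ \equiv\ \frac1{b+1}\,\frac{\partial f}{\partial\ell_j}\ \omega^{b+1}P\otimes\mu\otimes d\ell.\]
Since $y_j=[\pi^n](X_j)$ on $S_n$, the derivation $\partial/\partial\ell_j$ acts on functions of $x_n$ as $\pi^{-n}\partial_j$. Applying the relation $s-a_0$ times gives
\[\alpha\equiv\frac{\pi^{-n(h+s)}}{s!}(\partial^aF)(x_n)\,\omega^s\otimes\mu\otimes d\ell.\qedhere\]
\end{proof}

\subsection{Proof of the congruence}

\begin{proof}[Proof of theorem~\ref{thm:finite}]
The map $R[1/p]\to B'$ is an isometry, because $R/\pi\to\kappa$ is injective. Since $R_m$ is finite projective over $R$, we may check the estimate over $B'$. Both sides are sums over the components of $S_n$ over $R'$. The norms are ultrametric, so it suffices to treat one component with a uniform constant. Extend both sides linearly in $v_a$. An element of $\GL_h(\OO)$ transforms the $e_i^*$ and the $\partial_i$ by the same matrix, so the statement is equivariant. We may therefore assume that the component is the standard one.

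Now $\theta_i\in W'[[X,y]]^\times$. Write $X'=(X_1,\dots,X_d)$, and put
\[\theta_i^\natural(X)=\theta_i(X,[\pi^n]X')\in A^\times,\qquad\eta^\natural=\bigwedge_i\dlog\theta_i^\natural.\]
The units $\theta_i$ and $\theta_i^\natural$ have the same value at $x_n$. We have $\delta v=O(\pi^n)$. So by lemmas~\ref{lem:kummer} and \ref{lem:twist}, a cochain lifting the twisted symbol equals $c_{\eta^\natural}$, up to a coboundary and an error $O(\pi^n)$. This holds on each connected component over $B'$. Corestriction does not increase the norm of a cochain. By lemma~\ref{lem:residue} and (\ref{eq:trace-ev}), the left side of the theorem is therefore
\begin{equation}\label{eq:natural}
\ev_{a,m}(\psi^{n-m}\eta^\natural)+O(\pi^n).
\end{equation}

It remains to compare $\eta^\natural=F^\natural(X)\bo$ with the relative form $\eta=F(X,y)\bo$. Put $H=\psi^{n-m}F$. The substitution $y=[\pi^n]X'$ takes $d\ell_j$ to $\pi^n\omega_j$, so $F^\natural\equiv F(X,[\pi^n]X')$ modulo $\pi^n$. By the projection formula,
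\[\psi^{n-m}F^\natural\equiv H(X,[\pi^m]X')\pmod{\pi^n}.\]
The absolute form $\bigwedge_i\dlog\theta_i$ on $W'[[X,y]]$ is closed. Taking the coefficient of $d\ell_j\wedge\bo$ in its differential, we find
\[\partial F/\partial\ell_j\in\sum_i\partial_i\bigl(W'[[X,y]]\bigr).\]
By (\ref{eq:psi-partial}), $\partial H/\partial\ell_j$ is then divisible by $\pi^{n-m}$. The chain rule now gives
\[\partial^a\bigl(H(X,[\pi^m]X')\bigr)\equiv(\partial^aH)(X,[\pi^m]X')\pmod{\pi^n},\]
where on the right $\partial^a$ is taken with $y$ fixed. Evaluating at $x_m$ shows that (\ref{eq:natural}) equals $\ev_{a,m}(\psi^{n-m}\eta)+O(\pi^n)$.
\end{proof}

\section{The big dual exponential map}\label{sec:big}

We now deduce theorem~\ref{thm:intro-big} and apply it to Siegel units. Let $K$ be the completed fraction field of $R_n$ at a generic point of its special fiber. By \cite[theorem~5.12]{BK}, the Galois symbol $K^M_h(K)/p^n\to H^h(K,\Z/p^n(h))$ is an isomorphism. The \emph{residue} of a class is its tame symbol. It vanishes exactly when the class is a sum of symbols of units of $\OO_K$. We call $z\in H^h_{\mathrm{Iw}}$ \emph{unramified} if all residues of all the $z_n$ vanish.

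\begin{proof}[Proof of theorem~\ref{thm:intro-big}]
By lemma~\ref{lem:taylor}, for each $m$ and $l$ there is a unique element
\[\eta_{m,l}\in(\Omega_m/\cI_m^l)[1/p]\quad\text{with}\quad\ev_{a,m}(\eta_{m,l})=\lambda_{a,m}(z)\ \text{ for }|a|<l.\]
These elements are compatible as $l$ varies, and they commute with the base change $R\to R'$. This proves uniqueness. For existence we must show that they are integral and compatible under $\psi$.

First suppose that $z_n=\theta_n(x_n)$ as in part (2). The norms are ultrametric, so theorem~\ref{thm:finite} holds for sums of symbols with the same constant. It shows that
\[\eta_{m,l}=\lim_{n\to\infty}\psi^{n-m}(\dlog\theta_n)\bmod\cI_m^l,\]
where the limit is $\pi$-adic. Hence $\eta_{m,l}\in\Omega_m/\cI_m^l$. Since $\cI_{m+1}=\cI_m\cA_{m+1}$, the map $\psi$ is defined modulo $l$th powers, and the limit formula gives $\psi(\eta_{m+1,l})=\eta_{m,l}$. Passing to the limit over $l$ proves (1) in this case, and it proves (2).

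Now let $z$ be any unramified class. The map $R\to R'$ factors through the completion of $R_{(\pi)}$. So $R_n\to R_n\otimes_RR'$ factors through the product of the rings $\OO_K$ above. Over $R'$, the class $z_n$ is therefore a sum of symbols of units, and these units lift to $U_n$. The first case applies to the versal pair $(R',G_{R'})$. Thus the $\eta_{m,l}$ are integral and $\psi$-compatible over $R'$. By (\ref{eq:intersect}) and the projectivity in lemma~\ref{lem:taylor}, the same holds over $R$.
\end{proof}

\begin{cor}\label{cor:theta}
For $0\le i\le d$, let $(\theta_{i,n})_n$ be a sequence of units on $G$ which is compatible under the norm along $[\pi]$. Then the symbols $z_n=\{\theta_{0,n}(x_{0,n}),\dots,\theta_{d,n}(x_{d,n})\}$ form an unramified class, and
\[\Exp^*(z)=\bigl(\dlog\theta_{0,m}(X_0)\wedge\dots\wedge\dlog\theta_{d,m}(X_d)\bigr)_m.\]
\end{cor}
\begin{proof}
Factor $S_{n+1}\to S_n$ into $h$ steps, each of which multiplies one coordinate by $\pi$. The projection formula at each step shows that the $z_n$ are compatible. The trace of $\dlog$ of a unit is $\dlog$ of its norm, so the sequence in theorem~\ref{thm:intro-big}(2) is constant.
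\end{proof}

\begin{example}\label{ex:siegel}
Let $L=\Q_p$, and let $\Spf R$ be a small affine open in the completed modular curve of full level $M\ge3$, with $p\nmid M$. It may contain supersingular points. Let $(\mathcal E,P_0,P_1)$ be the universal object, and put $G=\mathcal E[p^\infty]$. For $c>1$ prime to $6pM$, let ${}_c\theta$ be the theta function of \cite[\S1.3]{K04}. It is a unit away from $\mathcal E[c]$ and is fixed by the norm along $[p]$. So corollary~\ref{cor:theta} applies to $\theta_{i,n}(X)={}_c\theta(X+p^{-n}P_i)$. The values $\theta_{i,n}(x_{i,n})$ are Siegel units of level $Mp^n$, and $z$ is the Beilinson-Kato class. Its big explicit reciprocity law reads
\[\Exp^*(z)=\bigl(\dlog{}_c\theta(X_0+p^{-m}P_0)\wedge\dlog{}_c\theta(X_1+p^{-m}P_1)\bigr)_m.\]
\end{example}

\section{Coleman theory for the Lubin-Tate tower}\label{sec:coleman}

In this section we prove theorem~\ref{thm:intro-coleman}. We first find generators for the groups of symbols, then construct all norm-compatible systems, and finally compute their forms.

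Let $k=\F_Q$, and let $G$ be the universal deformation of $G_0$ over $R=W[[u_1,\dots,u_d]]$. Let $\m$ be the maximal ideal of $R$. A bar will denote reduction modulo $\m$. Every $\cA_n$ equals $\cA=R[[X_0,\dots,X_d]]$, and we give $\cA$ and $\Omega=\cA\bo$ their profinite topologies. By \cite[\S4]{Dr}, $R_n$ is local with residue field $k$, and the $x_{i,n}$ generate its maximal ideal.

For $\bn=(n_0,\dots,n_d)$ with all $n_i\ge1$, let $\Spf R_\bn\subset G^h$ be the preimage of $S_1$ under $\prod_i[\pi^{n_i-1}]$. For $\bn=(n,\dots,n)$ this is $S_n$. Each $R_\bn$ is local with residue field $k$, and its maximal ideal $\M$ is generated by the images of the $X_i$. Put $Y_i=1+X_i$.

For $j,r\ge1$, let
\[\Sigma_\bn^{j,r}\subset H^h(B^{(j)}\otimes_RR_\bn,\Z/p^r(h))\]
be the subgroup generated by the symbols of units of $R_\bn$. We usually fix $j$ and $r$ and omit them. By the binomial series, there is an integer $\nu=\nu(j,r)$, independent of $\bn$, such that every element of $1+\m^\nu R_\bn$ is a $p^r$th power in $B^{(j)}\otimes_RR_\bn$. In particular $\Sigma_\bn$ is finite.

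\subsection{Generators for symbols}

We use three standard facts about $K_2$. For a local ring it is generated by Steinberg symbols \cite{DS}. The Galois symbol extends to $K_2$, as a Chern class, and this extension commutes with transfer for finite \'etale maps of regular $\Q$-algebras. Finally, when $1-ab$ is a unit there is a Dennis-Stein symbol $\langle a,b\rangle$. It equals $\{1-ab,b\}$ if $b$ is a unit, and
\begin{equation}\label{eq:DS}
\langle a,b\rangle+\langle a,c\rangle=\langle a,b+c-abc\rangle,\qquad\langle a,bc\rangle=\langle ab,c\rangle+\langle ac,b\rangle;
\end{equation}
see \cite[III.5.11]{Wb}. The next lemma is a variant of the usual description of the graded pieces of a unit filtration by differential forms, as in \cite{BK,LM}.

\begin{lem}\label{lem:generators}
Let $J\subset\M$ be an ideal of $R_\bn$. In $\Sigma_\bn$, every symbol with an entry in $1+J$ is a sum of symbols $\{f,Y_{i_1},\dots,Y_{i_d}\}$ with $f\in1+J$. The indices need not be distinct.
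\end{lem}
\begin{proof}
We may change one entry at a time, so it suffices to treat symbols of length two. Let $K(J)\subset K_2(R_\bn)\otimes\Z_{(p)}$ be generated by the $\langle a,b\rangle$ with $a\in J$. It contains the symbols in question. Work modulo $K(J\M)$, and let $a\in J$ and $b,b'\in\M$.

The second relation in (\ref{eq:DS}) gives $\langle a,cb\rangle\equiv\langle ac,b\rangle$ for every $c$. In particular $\langle a,bb'\rangle\equiv0$. Putting $e=b+b'-abb'$, the first relation gives
\[\langle a,b\rangle+\langle a,b'\rangle+\Bigl\langle a,\frac{abb'}{1-ae}\Bigr\rangle=\langle a,b+b'\rangle.\]
So $\langle a,b\rangle$ is additive in $b\in\M$. Since $\langle a,1\rangle=0$, the first relation also gives
\begin{equation}\label{eq:shift}
\langle a,1+b\rangle=\langle a,b/(1-a)\rangle\equiv\langle a,b\rangle.
\end{equation}
Every unit is the product of an element of $1+\M$ and a root of unity of order prime to $p$. Hence $K(J)/K(J\M)$ is generated by the $\langle a,b\rangle$ with $b\in\M$. Writing $b=\sum_ic_iX_i$, we get
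\[\langle a,b\rangle\equiv\sum_i\langle ac_i,Y_i\rangle=\sum_i\{1-ac_iY_i,Y_i\}.\]
Repeat the argument with $J\M$, $J\M^2$, and so on, until the ideal lies in $\m^\nu R_\bn$. By the equality in (\ref{eq:shift}), $K(\m^\nu R_\bn)$ is generated by symbols with an entry in $1+\m^\nu R_\bn$. These vanish in cohomology.
\end{proof}

Roots of unity of order prime to $p$ do not contribute to symbols. So the lemma with $J=\M$ applies to every element of $\Sigma_\bn$.

\begin{lem}\label{lem:stable}
If $\bn\ge\bn'$, then corestriction maps $\Sigma_\bn$ into $\Sigma_{\bn'}$.
\end{lem}
\begin{proof}
We may assume that $\bn$ and $\bn'$ differ only in the $i$th coordinate. Consider a generator from lemma~\ref{lem:generators}. The $Y_l$ with $l\ne i$ come from $R_{\bn'}$, and $\{Y_i,Y_i\}=\{Y_i,-1\}$. So at most two entries fail to come from $R_{\bn'}$. Apply the projection formula and the transfer on $K_1$ or $K_2$ for the finite free extension $R_\bn/R_{\bn'}$.
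\end{proof}

\begin{defn}\label{defn:U}
Put $\U=\varprojlim_{n,j,r}\Sigma_n^{j,r}$. The limit is taken along corestriction in $n$, restriction in $j$ and reduction in $r$.
\end{defn}

This is a profinite $\Z_p$-module. For $z\in\U$, the sections $\lambda_{a,m}(z)$ are defined over each $B^{(j)}_m$. They are compatible as $j$ varies, and they depend continuously on $z$.

\subsection{Norm-compatible systems}

Let $\varphi_i$ be the $R$-algebra endomorphism of $\cA$ which applies $[\pi]$ to $X_i$ and fixes the other variables. It is finite free of rank $Q$. Let $N_i:\cA^\times\to\cA^\times$ be its norm. By base change, $N_i$ computes the norm from $R_\bn$ when $n_i$ is lowered by one. Modulo $\m$, the map $\varphi_i$ is the purely inseparable map $X_i\mapsto X_i^Q$. Its trace is then zero and its norm is the $Q$th power. Since $k=\F_Q$, this gives
\begin{gather}
N_i(1+\m^b\cA)\subset1+\m^{b+1}\cA\quad(b\ge1),\label{eq:contract}\\
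N_if\equiv\Bigl(\prod_{l\ne i}\varphi_l\Bigr)(f)\pmod\m.\label{eq:norm-mod}
\end{gather}
Call an element of $\Sigma_\bn$ \emph{negligible} if it is a sum of symbols which have an entry in $1+\m R_\bn$.

\begin{lem}\label{lem:kill}
If $n_i\ge m+\nu$ for all $i$, then corestriction to $\Sigma_m$ kills the negligible elements of $\Sigma_\bn$.
\end{lem}
\begin{proof}
By lemma~\ref{lem:generators}, it suffices to consider $\{f,Y_{i_1},\dots,Y_{i_d}\}$ with $f\in1+\m\cA$. Since $d<h$, some index $l$ is not among $i_1,\dots,i_d$. Lower $n_l$ by $\nu$. The projection formula gives $\{N_l^\nu f,Y_{i_1},\dots,Y_{i_d}\}$, which vanishes by (\ref{eq:contract}).
\end{proof}

For $f=(f_0,\dots,f_d)\in(\cA^\times)^h$, put
\[\theta_f=\sum_{l=0}^d\{f_l,Y_0,\dots,\widehat{Y_l},\dots,Y_d\}\in K^M_h(\cA),\]
where the hat marks an omitted entry.

\begin{prop}\label{prop:systems}
The class $\Cor_{n,m}\theta_f(x_n)\in\Sigma_m^{j,r}$ is independent of $n\ge m+\nu$. These classes define an element $z(f)\in\U$, and every element of $\U$ has this form.
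\end{prop}
\begin{proof}
We corestrict the $l$th summand of $\theta_f$ from level $n+1$ to level $n$, one coordinate at a time. By lemma~\ref{lem:kill}, we may discard negligible elements at each step. First lower the $l$th coordinate. This replaces $f_l$ by $N_lf_l$, and by (\ref{eq:norm-mod}) we may replace that by $(\prod_{i\ne l}\varphi_i)(f_l)$. Next lower a coordinate $i\ne l$. All entries other than $Y_i$ are now pulled back along $\varphi_i$. So the effect is to remove $\varphi_i$ from the first entry and to replace $Y_i$ by $N_iY_i$, which is congruent to $Y_i$ modulo $\m$. After all $h$ steps we have recovered the $l$th summand of $\theta_f$ at level $n$. This proves independence of $n$. By lemma~\ref{lem:stable} we obtain $z(f)\in\U$.

Now let $z\in\U$, fix $m,j,r$, and put $n=m+\nu$. Write $z_n$ as in lemma~\ref{lem:generators}. A symbol with a repeated index can be rewritten with an entry $-1$. It is zero if $p$ is odd and negligible if $p=2$. So $z_n$ is the sum of some $\theta_f(x_n)$ and a negligible element. Hence $z$ and $z(f)$ have the same image in $\Sigma_m^{j,r}$. The continuous map $f\mapsto z(f)$ thus has dense image. Its source is compact, so it is surjective.
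\end{proof}

\begin{prop}\label{prop:limit}
The sequence $\psi^n(\dlog\theta_f)$ converges in $\Omega$. Its limit $\eta$ is fixed by $\psi$, and $\lambda_{a,m}(z(f))=\ev_{a,m}(\eta)$ for all $a$ and $m$.
\end{prop}
\begin{proof}
Fix $j$ and $n_0\ge m$. For all large $n$, the component of $z(f)$ in $\Sigma^{j,n_0}_{n_0}$ is $\Cor_{n,n_0}\theta_f(x_n)$. By the projection formula and theorem~\ref{thm:finite}, over $B^{(j)}_m$ we have
\[\lambda_{a,m}(z(f))=\ev_{a,m}(\psi^{n-m}\dlog\theta_f)+O(\pi^{n_0})\qquad(n\gg n_0).\]
So $\ev_{a,m}(\psi^n\dlog\theta_f)$ converges to $\lambda_{a,m}(z(f))$ on each affinoid. By lemma~\ref{lem:taylor}, the maps $\ev_{a,1}$ give a continuous injection of the compact space $\Omega$ into a product of copies of $B_1^{(1)}$. This injection is a closed embedding. Hence the sequence converges in $\Omega$, and the remaining claims follow by continuity.
\end{proof}

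\subsection{The Coleman isomorphism}

\begin{proof}[Proof of theorem~\ref{thm:intro-coleman}]
Part (1) follows from propositions~\ref{prop:systems} and \ref{prop:limit}. The closed embedding in the last proof shows that the form is determined by $z$, and that $\Exp^*:\U\to\Omega^{\psi=1}$ is a continuous homomorphism.

We prove (3) next. Write $Q=p^e$, and let $\mathsf C$ be the Cartier operator on $\overline\Omega=\Omega^h_{k[[X]]}$. The reduction of $\psi$ is the trace along $X\mapsto X^Q$, which is $\mathsf C^e$. Logarithmic forms are fixed by $\mathsf C$, so
\[\Exp^*(z(f))\equiv\dlog\bar\theta_f\pmod\m.\]
We therefore get a map $\U/p\to\overline\Omega{}^{\mathsf C=1}$.

\emph{Surjectivity.} Give $X_i$ and $dX_i$ degree one. Let $\beta\ne0$ be fixed by $\mathsf C$, and let $\beta_0$ be its homogeneous part of lowest degree $b\ge h$. The operator $\mathsf C$ divides degrees by $p$, so $\mathsf C\beta_0=0$. Thus $\beta_0$ is exact, and we can write
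\[\beta_0=\sum_ldg_l\wedge dX_0\wedge\dots\wedge\widehat{dX_l}\wedge\dots\wedge dX_d,\]
with $g_l$ homogeneous of degree $b-d\ge1$. If $f_l$ lifts $1+g_l$, then $\beta-\dlog\bar\theta_f$ is fixed by $\mathsf C$ and begins in degree greater than $b$. Iterating shows that the image of $\U$ is dense. It is compact, so it is everything.

\emph{Injectivity.} Suppose that $\dlog\bar\theta_f=0$. We use the Bloch-Kato-Gabber theorem in the following form: for a regular local $\F_p$-algebra with sufficiently large residue field, $\dlog:K^M_h/p\to\Omega^h$ is injective; see \cite[remarks~1.2 and 1.6]{LM}. Choose a sufficiently large extension $k'/k$ of finite degree prime to $p$, and put $\cA'=W_L(k')\otimes_W\cA$. Then $\bar\theta_f$ is divisible by $p$ in $K^M_h(k'[[X]])$. Steinberg relations lift along $\cA'\to k'[[X]]$. So in $K^M_h(\cA')$ we have
\[\theta_f=p\,\theta'+\theta'',\]
where $\theta''$ is a sum of symbols with an entry in $1+\m\cA'$.

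Lemmas~\ref{lem:generators}, \ref{lem:stable} and \ref{lem:kill} did not use (\ref{eq:norm-mod}), so they hold over $k'$. It follows that, over $k'$, each component of $z(f)$ is $p$ times a sum of symbols of units. Corestriction from $k'$ to $k$ preserves such sums, by lemma~\ref{lem:generators} and the projection formula. As $[k':k]$ is prime to $p$, each component of $z(f)$ lies in $p\Sigma_m^{j,r}$. These groups are finite, so $z(f)\in p\U$. This proves (3).

For (2), write $\dlog X=\bigwedge_i\dlog X_i$, and let $\phi$ be the $k$-linear map $X^b\dlog X\mapsto X^{Qb}\dlog X$ on $\overline\Omega$. Then $\psi\phi=1$, and $\phi$ is topologically nilpotent because all $b_i\ge1$. So $\sum_{i\ge1}\phi^i$ is a right inverse of $\psi-1$ on $\overline\Omega$. By the topological Nakayama lemma, $\psi-1$ is surjective on $\Omega$.

The module $\Omega$ is a product of copies of $R$, so it is projective as a profinite $R$-module. Hence the sequence
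\begin{equation}\label{eq:split}
0\longrightarrow\Omega^{\psi=1}\longrightarrow\Omega\xrightarrow{\psi-1}\Omega\longrightarrow0
\end{equation}
splits. Thus $\Omega^{\psi=1}$ is projective, and its reduction is $\overline\Omega{}^{\mathsf C^e=1}$. By Galois descent for $k/\F_p$, this reduction equals $k\otimes_{\F_p}\overline\Omega{}^{\mathsf C=1}$. Part (3) now says that $R\mathbin{\widehat\otimes}_{\Z_p}\U\to\Omega^{\psi=1}$ is an isomorphism modulo $\m$. By Nakayama's lemma it is surjective. It splits because its target is projective, so its kernel vanishes modulo $\m$. The kernel is therefore zero.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:point}]
The group $H$ is the pullback of $G$ along a local homomorphism $R\to\OO_K$. Since (\ref{eq:split}) splits, taking $\psi$-invariants commutes with this base change. Theorem~\ref{thm:intro-coleman}(2) then gives the first claim.

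For the second claim, a classical point of level one gives such an $H$, together with a point of the open polydisc $H^h$. By hypothesis, all Taylor coefficients of the specialization of $\Exp^*(z)$ vanish at that point. So this form is zero. The map $\U\to\OO_K\otimes_{\Z_p}\U$ is injective, so $z=0$ by the first claim.
\end{proof}

\end{document}
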